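# Distortion and Reflexive Spaces with Very Few Operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every separable superreflexive Banach space embeds into a separable *reflexive* space on which every operator is a scalar multiple of the identity plus a compact operator. We also prove that every separable superreflexive space is a quotient of a reflexive space all of whose subspaces have this property. The construction uses as a code the asymptotic sets with which Odell and Schlumprecht distorted Hilbert space.

## 1. Introduction

An infinite dimensional Banach space has the *scalar-plus-compact property* if every operator on it has the form $\lambda I+K$ with $K$ compact. Lindenstrauss [12] asked whether such a space exists. On the space of Gowers and Maurey [11] every operator is a scalar plus a strictly singular operator, but some of these strictly singular operators are not compact [10], [1]. Argyros and Haydon [5] answered the question with an isomorphic predual of $\ell_1$. It was then shown in [4] that every separable uniformly convex space embeds into a scalar-plus-compact space.

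These are $\mathcal L_\infty$-spaces, and so they are not reflexive. The known embedding theorems with reflexive range give less control of the operators. Extending work of Argyros and Felouzis [3], Argyros and Raikoftsalis [7] proved that every separable reflexive space is a quotient of a reflexive hereditarily indecomposable space and embeds into a reflexive indecomposable one. In the reflexive space of Argyros and Motakis [6] every operator has an invariant subspace, yet no subspace has the scalar-plus-compact property.

We show that the space in the embedding theorem of [4] can be taken reflexive. Scalars may be real or complex.

**Theorem 1.1.** *Every separable superreflexive space $E$ embeds into a separable reflexive space $Y$ with the scalar-plus-compact property. In fact, every operator from $Y$ into a quotient of $Y$ is a multiple of the quotient map plus a compact operator.*

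Thus Hilbert space, and each $L_p[0,1]$ with $1<p<\infty$, lies in a reflexive space on which, for complex scalars, every operator has a nontrivial closed invariant subspace [8]. Theorem 1.1 follows by applying the next result to $E^*$ and taking adjoints.

**Theorem 1.2.** *Every separable superreflexive space $E$ is a quotient of a separable reflexive space $Z$ such that every operator from a subspace of $Z$ into $Z$ is a multiple of the inclusion plus a compact operator.*

For the problem of finding nontrivial operators on subspaces, see [10] and [18].

Constructions of Gowers–Maurey type use the coding of Maurey and Rosenthal [13], which needs a sequence of nearly orthogonal sets meeting every block subspace. These sets are usually made as in Schlumprecht's space [17], from averages which lose most of their norm. An operator can be small on all such averages without being compact. In solving the distortion problem, Odell and Schlumprecht [14] found nearly orthogonal asymptotic sets in $\ell_p$ itself, where averaging loses nothing. Our plan is to code with their sets.

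In Section 2 we show that such sets can be reached by taking arithmetic means twice. The argument is that of [14, Section 3], where it is credited to Maurey. We give it in full because we need the form of the vectors it produces.

In Section 3 we construct a sum of Banach spaces in which every vector carries a weight in $\ell_r$ and every functional carries a weight in $\ell_{r'}$. The code is read from the weights. The inequality (3.1) that ties weights to vectors is modelled on interpolation, which Ferenczi [9] used to construct a hereditarily indecomposable space.

In Section 4 we lift the unit ball of $E$ to a tree. In Section 5 we take $Z$ to be a diagonal subspace of the sum of Section 3. The use of a diagonal comes from Davis, Figiel, Johnson and Pełczyński [2], and its combination with a thin set on a tree comes from [3] and [7]. Here the norms are tuned so that sums of $N$ terms of any seminormalized weakly null sequence in $Z$ grow like $N^{1/r}$, whatever happens in $E$.

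Subspaces are closed. Coordinates are indexed by $0,1,2,\dots$, and $Ix$ is the restriction of $x$ to the set $I$. We write $I<J$ if $\max I<\min J$. A finite nonempty set $A$ is *admissible* if $\#A\le\min A$. The conjugate exponent of $r$ is $r'$. The set of finitely supported probability vectors is $\mathcal P$. Products, quotients and powers of sequences are taken coordinatewise.

## 2. Asymptotic sets reached by two averagings

This section is devoted to the following form of the theorem of Odell and Schlumprecht.

**Theorem 2.1.** *Let $\varepsilon_j\downarrow0$. There are sets $B_j\subseteq\mathcal P$ with the following properties.*

a) *If $\nu\in B_i$, $\nu'\in B_j$ and $i<j$, then $\|\nu\wedge\nu'\|_1\le\varepsilon_i$.*

b) *Let $(\nu_n)$ be a block sequence in $\mathcal P$ and let $M$ be an infinite set. There are admissible sets $A_1<A_2<\cdots$ in $M$ whose means $\mu_l=(\#A_l)^{-1}\sum_{n\in A_l}\nu_n$ satisfy the following. For every $j$, every infinite set $M'$ contains an admissible $A$ with $(\#A)^{-1}\sum_{l\in A}\mu_l\in B_j$.*

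Put $n_0=1$ and $n_j=(10n_{j-1})^{j+1}$. In this section $\|\cdot\|$ is the mixed Tsirelson norm on $c_{00}$ given by
$$\|x\|=\max\Big\{\|x\|_\infty,\ \sup_{j\ge1}2^{-j}\|x\|_{(n_j)}\Big\},\qquad \|x\|_{(n)}=\sup_{I_1<\dots<I_n}\sum_{k=1}^n\|I_kx\|,$$
where the $I_k$ are intervals. It is 1-unconditional and $\|x\|_{(n)}\le\|x\|_1$. Let $U$ be the set of nonnegative finitely supported functionals of norm at most 1. If $u_1,\dots,u_d\in U$ are successive and $d\le n_j$, then $2^{-j}\sum u_l\in U$.

**Lemma 2.2.** *Let $x_1,\dots,x_{n_j}$ be successive and let $j\le k_1<\dots<k_{n_j}$. Suppose that $\|x_l\|_{(n_{k_l})}\le2$ for all $l$, and that $2^j\|x_l\|_1\le2^{k_{l+1}}$ for $l<n_j$. Then $\|\sum x_l\|_{(n_{j-1})}\le3\cdot2^{-j}n_j$.*

*Proof.* Let $N=n_{j-1}$, $\beta_0=0$ and $\beta_{d+1}=N(\beta_d+4)$. For an interval $J$ of indices write $x_J=\sum_{l\in J}x_l$. We claim that for $0\le d\le j$ and all $J$,
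$$\|x_J\|\le2^{1-d}\#J+\beta_d. \tag{2.1}$$
An interval of coordinates contains a run of whole vectors $x_l$ and cuts at most two others. So (2.1), for a given $d$ and all $J$, implies
$$\|x_J\|_{(N)}\le2^{1-d}\#J+\beta_{d+1}. \tag{2.2}$$

The case $d=0$ of (2.1) is clear. Assume it for some $d<j$. If $i<j$, then (2.2) bounds $2^{-i}\|x_J\|_{(n_i)}$ by $2^{-d}\#J+\beta_{d+1}$. If $i\ge j$, then $2^{-i}\|x_l\|_{(n_i)}\le2^{1-j}$ whenever $k_l\ge i$ or $k_{l+1}\le i$. At most one $l$ remains, and its term is at most $\|x_l\|\le2$. Hence $2^{-i}\|x_J\|_{(n_i)}\le2^{1-j}\#J+2$. Since also $\|x_J\|_\infty\le2$, we obtain (2.1) for $d+1$.

Now use (2.2) with $d=j$, together with $\beta_{j+1}\le(5N)^{j+1}\le2^{-j}n_j$. ∎

**Lemma 2.3.** *Among any $n_l^{\,l+1}$ successive vectors of $\mathcal P$ there is a consecutive run whose mean $\mu$ has the following property. There are $x\ge0$ and $u\in U$, both supported on $\operatorname{supp}\mu$, with*
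$$\|x\|_{(n_l)}\le2\quad\text{and}\quad\sum_k\mu(k)\log\frac{x(k)u(k)}{\mu(k)}\ge-1.$$

*Proof.* For $\nu\in\mathcal P$ consider the entropy $\mathcal E(\nu)=\max_{u\in U}\sum_k\nu(k)\log u(k)$. Let $u_\nu$ be a maximizer with the same support as $\nu$, and put $x_\nu=\nu/u_\nu$. Differentiating along the segment from $u_\nu$ to any $u\in U$ gives $\langle u,x_\nu\rangle\le1$. So $\|x_\nu\|\le1$.

Put $N=n_l$. For $0\le s\le l+1$, divide the given vectors into consecutive groups of $N^s$, and let $e_s$ be the average value of $\mathcal E$ on the means of these groups. Since $N^{l+1}\le n_{l+1}$, the sum of the maximizers of the given vectors, multiplied by $2^{-l-1}$, lies in $U$. Therefore $e_0-e_{l+1}\le(l+1)\log2$, and $e_{s-1}-e_s\le1$ for some $s$.

It follows that some group of size $N^s$ has mean $\mu=N^{-1}\sum_{i=1}^N\mu_i$, where the $\mu_i$ are the means of its subgroups of size $N^{s-1}$, and
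$$\mathcal E(\mu)\ge N^{-1}\sum_i\mathcal E(\mu_i)-1.$$
Take $u=u_\mu$ and $x=N^{-1}\sum x_{\mu_i}$. The sum in the statement equals $\mathcal E(\mu)-N^{-1}\sum\mathcal E(\mu_i)$. Two ordered families of $N$ intervals have fewer than $2N$ intersecting pairs, so $\|x\|_{(N)}\le2$. ∎

*Proof of Theorem 2.1.* Let $\nu\in B_j$ if there are $x,u\ge0$ such that

- $\|x\|_{(n_{j-1})}\le3$,
- $2^ju$ is a sum of at most $n_j$ successive elements of $U$,
- $\sum\nu\log(xu/\nu)\ge-1$.

For b), Lemma 2.3 gives admissible sets $A_1<A_2<\cdots$ in $M$, with means $\mu_l$ and associated vectors $x_l,u_l$. Given $j$ and $M'$, choose an admissible $A\subseteq M'$ with $n_j$ elements, so sparse that Lemma 2.2 applies to $(x_l)_{l\in A}$. Then $x=2^jn_j^{-1}\sum_Ax_l$ and $u=2^{-j}\sum_Au_l$ show that $n_j^{-1}\sum_A\mu_l\in B_j$.

For a), let $(x,u)$ and $(x',u')$ belong to $\nu\in B_i$ and $\nu'\in B_j$, where $i<j$. Put $\rho=xu$ and $\rho'=x'u'$. Then
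$$\sum\sqrt{\rho\rho'}\le\langle u,x'\rangle^{1/2}\langle u',x\rangle^{1/2}\le3\cdot2^{-i/2}.$$
Also
$$\sum\nu\log^+(\nu/\rho)\le1+\sum\nu\log^+(\rho/\nu)\le1+\|\rho\|_1\le4.$$
So $\nu\le e^t\rho$ off a set of $\nu$-measure at most $4/t$, and the same holds for $\nu'$ and $\rho'$. Hence
$$\|\nu\wedge\nu'\|_1\le3e^t2^{-i/2}+8/t.$$
With $t=(i\log2)/4$ the right side tends to $0$ as $i\to\infty$. Passing to a subsequence of $(B_j)$ gives a). ∎

## 3. A sum of Banach spaces with few operators

Fix a rational $r>1$ and separable reflexive spaces $X_0,X_1,\dots$. Let $D_k$ be a countable dense subset of $X_k^*$, closed under linear combinations with real algebraic coefficients.

Below, $G$ denotes a sequence with $G(k)\in X_k$, and $F$ denotes a finitely supported sequence with $F(k)\in X_k^*$. We write $\langle F,G\rangle=\sum_kF(k)(G(k))$. Let $D$ be the countable set of those $F$ with $F(k)\in D_k$ for all $k$. A bounded sequence $(G_n)$ is *escaping* if $\|G_n(k)\|\to0$ for each $k$.

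**Theorem 3.1.** *There is a reflexive space $\mathcal X$, with bimonotone Schauder decomposition $(X_k)$ and with the given norm on each $X_k$, such that the following hold.*

a) *$\sum\|G_i\|^r\le\|\sum G_i\|^r$ for successive $G_i$.*

b) *Every block sequence in the unit ball has a subsequence $(G_i)$ with $\|\sum_{i\in A}G_i\|\le36(\#A)^{1/r}$ for all admissible $A$.*

c) *There are finite sets $\Phi_{n,k}\subseteq D_k$, $k\le n$, with the following property. If $G$ is supported in $[0,n]$ and each $G(k)$ is annihilated by $\Phi_{n,k}$, then $\|G\|^r\le\sum_k\|G(k)\|^r$.*

d) *Let $V$ be a subspace of $\mathcal X$ and $T:V\to\mathcal X$ an operator. There is a scalar $\lambda$ such that $\|Tv_n-\lambda v_n\|\to0$ whenever $(v_n)\subseteq V$ and $(Tv_n)$ are both escaping.*

We first define the space. Hölder's inequality gives
$$\langle\nu^{1/r'},\nu'^{\,1/r}\rangle\le\|\nu\wedge\nu'\|_1^{1/r'}+\|\nu\wedge\nu'\|_1^{1/r}\qquad(\nu,\nu'\in\mathcal P).$$
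So we may fix sets $B_j$ as in Theorem 2.1 for which the left side is at most $256^{-\min(i,j)}$ whenever $\nu\in B_i$, $\nu'\in B_j$ and $i\ne j$.

A *triple* is $(G,\eta,\zeta)$ and a *pair* is $(F,\xi)$, where all entries are finitely supported and $\eta,\zeta,\xi$ are nonnegative scalar sequences. The pair *accepts* the triple if
$$|\langle F,JG\rangle|^2\le\langle\xi,J\eta\rangle\,\|J\zeta\|_r\quad\text{for every interval }J. \tag{3.1}$$
For a set $\mathcal D$ of triples, $\mathcal D^\circ$ is the set of pairs accepting all of them. For a set $\mathcal K$ of pairs, $\mathcal K^\circ$ is the set of triples accepted by all of them. Sets of the form $\mathcal D^\circ$ are called *closed*. An intersection of closed sets is closed, and a closed set satisfies $\mathcal K=\mathcal K^{\circ\circ}$.

The *range* of a pair is the smallest interval containing the supports of both entries. A *coordinate pair* is $(F,e_k)$, where $F$ is supported at $k$ and $\|F(k)\|\le1$.

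Consider the finite sequences $(F_i,\xi_i)_{i=1}^L$ of pairs with ranges $R_1<\dots<R_L$, such that $F_i\in D$ and $\xi_i^{r'}$ is a probability vector with rational entries. There are countably many. Choose an injection $\sigma$ from this set into the positive integers, whose value on each sequence exceeds $\max R_L$.

Such a sequence is *special* if $L\le\min R_1$ and, for $i\ge2$,
$$\xi_i^{r'}\in B_{j_i}\quad\text{and}\quad j_i\le\min R_i,\qquad\text{where }j_i=\sigma\big((F_h,\xi_h)_{h<i}\big).$$
We call $j_i$ the *type* of the $i$-th term. The *sum pair* of a special sequence is $(\frac18\sum F_i,\sum\xi_i)$.

Let $\mathcal K$ be the smallest closed set which contains the coordinate pairs, and which contains the sum pair of every special sequence whose terms it contains. For any triple $\tau$ the set $\mathcal K\cap\{\tau\}^\circ$ is closed. Minimality therefore gives an induction principle.

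> **(I)** A triple $\tau$ lies in $\mathcal K^\circ$ provided it is accepted by the coordinate pairs, and by the sum pair of every special sequence whose terms lie in $\mathcal K$ and accept $\tau$.

Define
$$\|G\|^2=\inf\{\|\eta\|_r\|\zeta\|_r:(G,\eta,\zeta)\in\mathcal K^\circ\}.$$
We say that $\eta$ *dominates* $G$ if $(G,\eta,\eta)\in\mathcal K^\circ$. In that case $\|G\|\le\|\eta\|_r$.

**Proposition 3.2.** *This formula defines a norm, which is bimonotone, agrees with the given norm on each $X_k$, and satisfies Theorem 3.1 a) and c). Moreover:*

i) *If $(F,\xi)\in\mathcal K$, then $\|F\|^2\le\|\xi\|_{r'}$.*

ii) *If $F$ is supported in an interval $I$, then $(F,\xi)\in\mathcal K$ for some $\xi$ supported in $I$ with $\|\xi\|_{r'}\le\|F\|^2$.*

iii) *If $(F_l,\xi_l)\in\mathcal K$ have successive ranges, $a_l\ge0$ and $\sum a_l^{r'}\le1$, then $(\sum a_lF_l,\sum a_l\xi_l)\in\mathcal K$.*

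*Proof.* Membership in $\mathcal K^\circ$ is preserved by increasing $\eta$ or $\zeta$, by restricting all three entries to an interval, and by passing to $(aG,b\eta,c\zeta)$ with $b,c\ge0$ and $|a|^2\le bc$. If $(G_i,\eta_i,\zeta_i)\in\mathcal K^\circ$ and $(t_i)$ is a probability vector, then by the Cauchy–Schwarz and Jensen inequalities
$$\Big(\sum t_iG_i,\ \sum t_i\eta_i,\ \big(\sum t_i\zeta_i^r\big)^{1/r}\Big)\in\mathcal K^\circ. \tag{3.2}$$

If $G$ is supported at $k$, only one term of a special sequence acts on it. So (I) shows that $\|G(k)\|e_k$ dominates $G$. Conversely, the coordinate pairs force $\|G(k)\|^2\le\eta(k)\zeta(k)$ for every triple in $\mathcal K^\circ$. These facts give a bimonotone norm extending the given norms. For disjoint intervals $I_i$ we have
$$\sum_i(\|I_i\eta\|_r\|I_i\zeta\|_r)^{r/2}\le(\|\eta\|_r\|\zeta\|_r)^{r/2},$$
and this gives a).

For c), let $\Phi_{n,k}$ consist of the $k$-th coordinates of all functionals occurring in sequences whose $\sigma$-value is at most $n$. Let $G$ be as in c), and put $\eta(k)=\|G(k)\|$. In a special sequence, let $R_a$ be the last range meeting $[0,n]$. If $a\ge2$ then $j_a\le n$, so $F_1,\dots,F_{a-1}$ annihilate every restriction of $G$. Thus only one term acts on $G$, and (I) shows that $\eta$ dominates $G$.

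Part i) is immediate. For ii) we may assume $\|F\|=1$. Let $\mathcal C$ be the set of $\eta$ supported in $I$ for which there is $(G,\eta,\zeta)\in\mathcal K^\circ$ with $\|\zeta\|_r\le1$ and $\operatorname{Re}\langle F,G\rangle\ge1$. By (3.2) this set is convex, and it misses the open unit ball of $\ell_r$. So there is $\xi\ge0$ supported in $I$ with $\|\xi\|_{r'}\le1$ and $\langle\xi,\eta\rangle\ge1$ on $\mathcal C$.

Now take $(G,\eta,\zeta)\in\mathcal K^\circ$ and an interval $J\subseteq I$ with $a=\langle F,JG\rangle\ne0$. Then $b=\|J\zeta\|_r>0$, and $(JG/a,\ bJ\eta/|a|^2,\ J\zeta/b)\in\mathcal K^\circ$. Hence $b\langle\xi,J\eta\rangle\ge|a|^2$. This shows that $(F,\xi)\in\mathcal K^{\circ\circ}=\mathcal K$.

For iii), let $R_l$ be the ranges and let $(G,\eta,\zeta)\in\mathcal K^\circ$. Then
$$\sum_la_l|\langle F_l,JG\rangle|\le\Big(\sum_la_l\langle\xi_l,J\eta\rangle\Big)^{1/2}\Big(\sum_la_l\|(J\cap R_l)\zeta\|_r\Big)^{1/2}.$$
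By Hölder's inequality the last sum is at most $\|J\zeta\|_r$. ∎

Let $\mathcal X$ be the completion. For a finite interval $I$ put $\phi_I=\sum_{k\in I}2^{-k}e_k$. Both of our upper estimates come from the next lemma. The small vector $\phi_I$ absorbs the error terms, so that no constant is lost in applying (I).

**Lemma 3.3.** *Let $\eta_n$ dominate $G_n$ for $n\le N$, both being supported in $I_n$, where $I_1<\dots<I_N$ are intervals and $N\le\min I_1$. Put $I=[\min I_1,\max I_N]$. Assume the following for every special sequence $(F_i,\xi_i)$ in $\mathcal K$ and every $a$ with $m=\max R_a\in I$.*

> $(*)$ *Let $\bar n$ be the first index with $\max I_{\bar n}\ge m$. Then the pairs $(i,n)$ with $i>a$, $n>\bar n$ and $|\langle F_i,G_n\rangle|>8^{-m}$ all have the same $i$, or all have the same $n$.*

*Then $\eta=\sum\eta_n+\phi_I$ dominates $G=\frac1{12}\sum G_n$.*

*Proof.* The coordinate pairs accept $(G,\eta,\eta)$. Take a special sequence of length $L$ whose terms lie in $\mathcal K$ and accept this triple. Put $S=\sum F_i$ and $\xi=\sum\xi_i$. Fix an interval $J$, which we may assume lies in $I$, and put
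$$\Delta^2=\langle\xi,J\eta\rangle\|J\eta\|_r.$$
By (I) it suffices to show that $|\langle S,JG\rangle|\le8\Delta$.

For every interval $J'\subseteq J$ we have
$$|\langle F_i,J'G\rangle|\le\Delta\qquad\text{and}\qquad\tfrac1{12}|\langle S,J'G_n\rangle|\le\tfrac23\Delta. \tag{3.3}$$
The first inequality holds by assumption. The second holds because the sum pair lies in $\mathcal K$ and $\eta_n\le\eta$.

If at most two of the ranges $R_i$ meet $J$, we are done. Otherwise let $R_{a-1}$ and $R_a$ be the first two which do. Then $R_a\subseteq J$. Put $m=\max R_a$. Since $\|\xi_a\|_1\ge1$ and $\eta\ge\phi_I$, we have $\Delta\ge2^{-m}$. Also $L\le m$ and $N\le m$.

By $(*)$ there are $i^*>a$ and $n^*$ such that $|\langle F_i,G_n\rangle|\le8^{-m}$ whenever $i>a$, $n>\bar n$, $i\ne i^*$ and $n\ne n^*$. The terms $F_{a-1}$, $F_a$ and $F_{i^*}$ contribute at most $3\Delta$ to $\langle S,JG\rangle$. What remains is $\langle S,J_1G\rangle+\langle S,J_2G\rangle$, where $J_1$ is the part of $J$ between $R_a$ and $R_{i^*}$, and $J_2$ is the part after $R_{i^*}$.

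Consider $G_{\bar n}$, $G_{n^*}$, and the vector $G_n$ with $\max J\in I_n$, if there is one. By (3.3) these contribute at most $6\cdot\frac23\Delta=4\Delta$ to the remainder. Any other $G_n$ which contributes has $n>\bar n$ and $I_n\subseteq J$. Together they contribute at most $LN8^{-m}\le2^{-m}\le\Delta$. The total is at most $8\Delta$. ∎

**Lemma 3.4.** *Let $\eta_n$ dominate $G_n$, with $\|\eta_n\|_r\le2$, both being supported in $I_n$, where $0<I_1<I_2<\cdots$. There is an infinite set $M$ such that the conclusion of Lemma 3.3 holds for $(G_n)_{n\in A}$ whenever $A\subseteq M$ is admissible.*

*Proof.* We begin with two counting facts. Fix $\delta>0$.

First, if $\|\xi\|_{r'}=1$, then $\langle\xi,\eta_n\rangle>\delta$ for at most $(2/\delta)^{r'}$ values of $n$.

Second, if $\|\eta\|_r\le2$, then the number of $j$ for which some $\nu\in B_j$ has $\langle\nu^{1/r'},\eta\rangle>\delta$ is bounded in terms of $\delta$ alone. Indeed, take $t$ such vectors $\nu$ from distinct sets $B_j$ with $j\ge j_0$. Assign each coordinate to one vector which is largest there, and delete it from the others. The vectors become disjoint, and each loses mass at most $t\varepsilon_{j_0}$. Therefore
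$$t\delta\le2t^{1/r'}+2t(t\varepsilon_{j_0})^{1/r'}.$$
This fails if $t$, and then $j_0$, is chosen large enough in terms of $\delta$.

Put $m_n=\max I_n$ and $\delta_n=64^{-m_n}/2$. Call $n<n'<n''$ *bad* if there are a special sequence of length at most $m_n$ and indices $i<i'$ with
$$\langle\xi_i,\eta_{n'}\rangle>\delta_n\quad\text{and}\quad\langle\xi_{i'},\eta_{n''}\rangle>\delta_n.$$
Fix $n$ and $n''$. By the second fact, the number of possibilities for the type $j_{i'}$ is bounded in terms of $n$. That type determines all the preceding terms, of which there are fewer than $m_n$. By the first fact, the number of $n'$ making $(n,n',n'')$ bad is then bounded in terms of $n$ alone. Hence no infinite set has all its triples bad. By Ramsey's theorem there is an infinite $M$ with no bad triple.

Let $A\subseteq M$ be admissible, so that $\#A\le\min I_{\min A}$. In the situation of $(*)$ the special sequence has length at most $m\le m_{\bar n}$. Since $|\langle F_i,G_n\rangle|^2\le2\langle\xi_i,\eta_n\rangle$, each pair $(i,n)$ considered in $(*)$ has $\langle\xi_i,\eta_n\rangle>\delta_{\bar n}$. Take two such pairs $(i,n')$ and $(i',n'')$ with $n'<n''$. The order of the supports gives $i\le i'$, and $i<i'$ would make $(\bar n,n',n'')$ bad. So $i=i'$, and $(*)$ follows. ∎

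*Proof of Theorem 3.1.* A finitely supported vector of norm at most 1 is dominated by some $\eta$ with $\|\eta\|_r\le2$, supported in any prescribed interval containing its support. So b) follows from Lemma 3.4. The decomposition is boundedly complete by a) and shrinking by b). Since each $X_k$ is reflexive, so is $\mathcal X$ [16].

It remains to prove d). Call $(v_n,F_n)$ a *test sequence* if $(v_n)\subseteq V$ and $(Tv_n)$ are escaping, and $(F_n)$ is bounded with $\min\operatorname{supp}F_n\to\infty$. We claim that for every test sequence
$$\langle F_n,v_n\rangle\to0\quad\text{implies}\quad\langle F_n,Tv_n\rangle\to0. \tag{3.4}$$

Suppose not. We scale, perturb $F_n$ slightly, and pass to a subsequence. We obtain $\delta>0$ and intervals $0<I_1<I_2<\cdots$ such that $F_n\in D$ is supported in $I_n$, and
$$\|v_n\|,\|F_n\|<\tfrac13,\qquad\operatorname{Re}\langle F_n,Tv_n\rangle\ge\delta,\qquad\langle F_n,v_n\rangle\to0,$$
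$$\|v_n-I_nv_n\|\le2^{-n},\qquad\|Tv_n-I_nTv_n\|\le2^{-n}.$$
Put $G_n=I_nv_n$. By Proposition 3.2 there are $\eta,\zeta,\xi$ supported in $I_n$, with $(G_n,\eta,\zeta)\in\mathcal K^\circ$, $(F_n,\xi)\in\mathcal K$ and $\|\eta^r+\zeta^r+\xi^{r'}\|_1<1$. Choose a rational probability vector $\nu_n\ge\eta^r+\zeta^r+\xi^{r'}$ whose support is $I_n$. Then $\nu_n^{1/r}$ dominates $G_n$, and $(F_n,\nu_n^{1/r'})\in\mathcal K$.

For a rational $t\in\mathcal P$ write
$$G^t=\sum t(n)^{1/r}G_n,\qquad F^t=\sum t(n)^{1/r'}F_n,\qquad\nu^t=\sum t(n)\nu_n.$$
Then $F^t\in D$, and $(F^t,(\nu^t)^{1/r'})\in\mathcal K$ by Proposition 3.2 iii). Let $R^t$ be the range of this pair. We have $\langle F^t,G^t\rangle\to0$ as $\min R^t\to\infty$.

Lemma 3.4 gives a set $M$ for $(G_n)$. Theorem 2.1 b) gives admissible sets $A_l\subseteq M$ for $(\nu_n)$. If $s_l$ is the uniform probability vector on $A_l$, then $G^{s_l}/12$ is dominated by $(\nu^{s_l})^{1/r}+\phi_{R^{s_l}}$, which has norm at most 2. Apply Lemma 3.4 to this new sequence to get a set $M'$, and use Theorem 2.1 b) inside $M'$. We conclude that for every $j$ there are rational $t$, with $\min R^t$ as large as we please, such that
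$$\nu^t\in B_j\quad\text{and}\quad(\nu^t)^{1/r}+2\phi_{R^t}\text{ dominates }G^t/144. \tag{3.5}$$

Fix $L\ge2$. Using (3.5), choose $t_1,\dots,t_L$ in turn so that $(F^{t_l},(\nu^{t_l})^{1/r'})_{l\le L}$ is a special sequence. Denote its types by $j_l$ and put $m_l=\max R^{t_l}$. We choose each $t_l$, $l\ge2$, so far out that
$$\|2\phi_{R^{t_l}}\|_r\le256^{-m_{l-1}}\quad\text{and}\quad|\langle F^{t_l},G^{t_l}\rangle|\le8^{-m_{l-1}}. \tag{3.6}$$

We check $(*)$ for the vectors $U_l=G^{t_l}/144$, whose dominating vectors in (3.5) have norm at most 2. Let $(F_i',\xi_i')$ be any special sequence in $\mathcal K$, with types $j_i'$, and let $a,m,\bar n$ be as in $(*)$. If $i>a$ and $l>\bar n$, then $j_i'>m$ and $j_l>m_{l-1}\ge m$. If moreover $j_i'\ne j_l$, then the choice of the sets $B_j$ and (3.6) give
$$|\langle F_i',U_l\rangle|^2\le2(256^{-m}+256^{-m})\le64^{-m}.$$
If $j_i'=j_l$, then $i=l$ and the two special sequences have the same first $l-1$ terms. Let $l^*$ be the largest index for which this happens. For every smaller such $l$ we have $F_l'=F^{t_l}$, and so $|\langle F_l',U_l\rangle|\le8^{-m}$ by (3.6). Thus only the pair $(l^*,l^*)$ can occur in $(*)$.

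Lemma 3.3 now yields
$$\Big\|\sum_lG^{t_l}\Big\|\le12^3(2L^{1/r}+1).$$
On the other hand the sum pair lies in $\mathcal K$. By Proposition 3.2 i), the functional $S=\sum_lF^{t_l}$ satisfies $\|S\|\le8L^{1/(2r')}$.

Put $a_n=\sum_lt_l(n)^{1/r}\le1$ and $v=\sum a_nv_n\in V$. Then $\|v-\sum_lG^{t_l}\|\le1$ and $\|Tv-\sum a_nI_nTv_n\|\le1$. Hence
$$\delta L\le\Big|\Big\langle S,\sum_na_nI_nTv_n\Big\rangle\Big|\le8L^{1/(2r')}\Big(\|T\|\big(12^3(2L^{1/r}+1)+1\big)+1\Big).$$
This is false for large $L$, because $\frac1r+\frac1{2r'}<1$. So (3.4) holds.

Finally, let $\Lambda$ be the set of limits of $(\langle F_n,v_n\rangle,\langle F_n,Tv_n\rangle)$ along test sequences. It is closed under scalar multiples. It is also closed under addition: given two test sequences, move the second so far out that the cross terms tend to $0$, and add them. By (3.4), $(0,1)\notin\Lambda$. So $\Lambda\subseteq\{(z,\lambda z):z\text{ scalar}\}$ for some $\lambda$.

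Suppose that $(v_n)$ and $(Tv_n)$ are escaping and that $\|Tv_n-\lambda v_n\|\not\to0$. Functionals which almost norm $Tv_n-\lambda v_n$ give, along a subsequence, a test sequence whose limit lies off this line. That is a contradiction. ∎

## 4. Lifting a superreflexive space to a tree

By the main theorem of [15], every separable superreflexive space embeds into a reflexive space with a finite dimensional decomposition whose block sequences satisfy an upper $\ell_p$ and a lower $\ell_q$ estimate, for some $1<p\le q<\infty$. Apply this to $E^*$ and dualize. We see that $E$ is a quotient of a space of the same kind.

In proving Theorem 1.2 we may therefore assume that $E$ has a bimonotone finite dimensional decomposition $(E_m)_{m\ge1}$ such that, for successive blocks $z_i$,
$$C_0^{-1}\Big(\sum\|z_i\|^q\Big)^{1/q}\le\Big\|\sum z_i\Big\|\le C_0\Big(\sum\|z_i\|^p\Big)^{1/p}. \tag{4.1}$$
Fix a rational $r$ with $1<r<p$.

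Let $\Gamma_m$ be a finite $2^{-m-1}$-net of nonzero vectors in the unit ball of $E_m$. Let $\mathcal T$ be the set of sequences $t=(z_1,\dots,z_m)$ with $m\ge1$, $z_i\in\Gamma_i$ and $\|\sum z_i\|\le2$, ordered by extension. The *level* of $t$ is $m$, and we write $z_t=z_m$. Intervals and successive blocks in $c_{00}(\mathcal T)$ refer to levels. Define $Q:c_{00}(\mathcal T)\to E$ and vectors $w_t$ by
$$Qe_t=z_t/\|z_t\|,\qquad w_t=\sum_{s\preceq t}\|z_s\|e_s.$$
Then $Qw_t=z_1+\dots+z_m$, and every point of the unit ball of $E$ is within $3/4$ of some $Qw_t$.

A set $A\subseteq\mathcal T$ is *convex* if $s\preceq t\preceq u$ and $s,u\in A$ imply $t\in A$. Intersections of convex sets are convex. So are intervals of levels, and so are unions of the subtrees $\mathcal T_t=\{u:u\succeq t\}$. Put
$$\|x\|_0=\sup\Big(\sum_j\|Q(A_jx)\|^q\Big)^{1/q},$$
where the supremum is over convex sets $A_1,A_2,\dots$ lying in successive intervals of levels. Let $X$ be the completion.

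Restriction to a convex set is a contraction on $X$, and $\|Qx\|\le\|x\|_0$. Successive blocks in $X$ satisfy the lower $\ell_q$ estimate with constant 1. By (4.1) and Minkowski's inequality they satisfy the upper $\ell_p$ estimate with constant $C_0$. So $X$ is reflexive. A convex set meets each branch in a segment, so (4.1) also gives $\|w_t\|_0\le2C_0$.

Let $W$ be the absolutely convex hull of the vectors $Jw_t/(2C_0)$, where $J$ is an interval. Let $\|\cdot\|_W$ be its gauge on $c_{00}(\mathcal T)$. Then $\|w\|_0\le\|w\|_W$. For $x\in X$ define
$$[x]_m=\sup_{J_1<\dots<J_m}\sum_{l=1}^m\|J_lx\|_0,\qquad\|x\|_n=2^{-n/r'}\inf_{w\in c_{00}(\mathcal T)}\big(\|w\|_W+[x-w]_{2^n}\big).$$
For $n=0$ this agrees with the earlier definition. In general
$$2^{-n/r'}\|x\|_0\le\|x\|_n\le2^{n/r}\|x\|_0,\qquad\|w\|_n\le2^{-n/r'}\|w\|_W. \tag{4.2}$$

The next two lemmas show that adding $2^k$ blocks acts like a shift of the index $n$ by $k$.

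**Lemma 4.1.** *There is a constant $C_1$ with the following property. Let $N=2^k$, let $y_1,\dots,y_N\in c_{00}(\mathcal T)$ be successive, and suppose that $\|y_i\|_n\le b_n$ for all $i$ and all $n\le n^*$. Then*
$$\Big(\sum_{n\le n^*}\Big\|\sum_iy_i\Big\|_n^r\Big)^{1/r}\le C_1N^{1/r}\Big(\sum_{n\le n^*}b_n^r\Big)^{1/r}.$$

*Proof.* Suppose first that $n\ge k$, and put $m=2^{n-k}$. Choose decompositions $y_i=w^i+x^i$ which nearly attain $\|y_i\|_{n-k}$. Restriction to an interval increases neither $\|\cdot\|_W$ nor $[\cdot]_m$. So we may assume that both summands are supported in the smallest interval of levels containing the support of $y_i$, which we call its range.

Given $Nm$ successive intervals, let $m_i$ of them meet the range of $y_i$. Then $\sum m_i\le Nm+N$, and so $\sum\lceil m_i/m\rceil\le3N$. Since $[x^i]_{m_i}\le\lceil m_i/m\rceil[x^i]_m$, we get $[\sum x^i]_{2^n}\le3N\max_i[x^i]_m$. Also $\|\sum w^i\|_W\le N\max_i\|w^i\|_W$. Therefore
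$$\Big\|\sum y_i\Big\|_n\le4N2^{-k/r'}b_{n-k}=4N^{1/r}b_{n-k}.$$

Now suppose that $n<k$. Given $2^n$ successive intervals, let the $l$-th meet the ranges of $m_l$ of the vectors $y_i$. Then $\sum m_l\le2N$. The upper $\ell_p$ estimate and Hölder's inequality give $[\sum y_i]_{2^n}\le C_0b_02^{n/p'}(2N)^{1/p}$. Hence
$$\Big\|\sum y_i\Big\|_n\le2C_0b_0N^{1/r}\,2^{-(k-n)(1/r-1/p)}.$$
Since $r<p$, the lemma follows by summing over $n$. ∎

**Lemma 4.2.** *Let $(y_i)$ be a block sequence in $X$ with $\|y_i\|_0\ge c>0$, and let $N=2^k$. There is an infinite set $M$ such that $\|\sum_{i\in A}y_i\|_k\ge cN^{1/r}/4$ for all $A\subseteq M$ with $\#A=N$.*

*Proof.* Let $J_i$ be the range of $y_i$. Choose $f_i$ of norm one, supported in $J_i$, with $f_i(y_i)=\|y_i\|_0$. For a node $t$ at level $\min J_i$ put
$$\mu_i(t)=|f_i(\mathcal T_ty_i)|/\|y_i\|_0.$$
Every union of the subtrees $\mathcal T_t$ is convex. So every subsum of the numbers $f_i(\mathcal T_ty_i)$ has modulus at most $\|y_i\|_0$, and therefore $\sum_t\mu_i(t)\le4$.

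For $h<i$, call such a node $t$ *$h$-heavy* if $\|J_hw_t\|_0>2C_0/N$. By the lower $\ell_q$ estimate, a node is $h$-heavy for at most $N^q$ values of $h$. Hence
$$\sum_{h<i}\mu_i\{t:t\text{ is }h\text{-heavy}\}\le4N^q.$$
By Ramsey's theorem there is an infinite $M$ such that $\mu_i\{t:t\text{ is }h\text{-heavy}\}\le1/(2N)$ whenever $h<i$ are in $M$.

Let $A\subseteq M$ have $N$ elements. For $i\in A$, let $g_i$ be the restriction of $f_i$ to the union of those $\mathcal T_t$ for which $t$ is not $h$-heavy for any $h\in A$ with $h<i$. Then $\|g_i\|\le1$ and $\operatorname{Re}g_i(y_i)\ge c/2$. The functional $g=\sum_Ag_i$ satisfies $|g(x)|\le[x]_N$.

Next we evaluate $g$ on $w=Jw_u/(2C_0)$. Let $h$ be the first element of $A$ with $\|J_hw_u\|_0>2C_0/N$, if there is one. For earlier $i\in A$ we have $|g_i(w)|\le1/N$, and $|g_h(w)|\le1$. For later $i\in A$ we have $g_i(w)=0$, because the ancestor of $u$ at level $\min J_i$, if it exists, is $h$-heavy. Thus $|g|\le2$ on $W$.

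It follows that $|g(x)|\le2N^{1/r'}\|x\|_k$ for all $x$. Take $x=\sum_Ay_i$. ∎

## 5. Every separable superreflexive space is a quotient of a space with few operators

Apply Theorem 3.1 to the spaces $X_n=(X,\|\cdot\|_n)$. For $D_n$ take the finitely supported functionals on $\mathcal T$ with algebraic coordinates. For $x\in X$ write $\hat x=(x,x,x,\dots)$, and let
$$Z=\{G\in\mathcal X:G=\hat x\text{ for some }x\in X\}.$$
This is a closed subspace of $\mathcal X$, so it is separable and reflexive.

The map $\hat x\mapsto Qx$ from $Z$ to $E$ has norm at most 1. By (4.2), the vectors $\hat w_t$ lie in $Z$ and have norm at most $2C_0\sum_n2^{-n/r'}$. Every point of the unit ball of $E$ is within $3/4$ of the image of one of them. Hence the map is onto, and $E$ is a quotient of $Z$.

By (4.2), a bounded sequence $(\hat x_i)$ in $Z$ is escaping if and only if $\|x_i\|_0\to0$.

**Proposition 5.1.** *Let $(\hat x_i)$ be a weakly null sequence in $Z$.*

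a) *There are a constant $C$ and a subsequence with the following property. For each $N=2^k$, and all sets $A$ with $\#A=N$ and $\min A$ sufficiently large,*
$$\Big\|\sum_{i\in A}\hat x_i\Big\|\le CN^{1/r}\quad\text{and}\quad\Big\|\sum_{i\in A}x_i\Big\|_0\le CN^{1/p}.$$

b) *If $\inf\|\hat x_i\|>0$, there is $c>0$ such that for each $N=2^k$ there are sets $A$, with $\#A=N$ and $\min A$ arbitrarily large, for which $\|\sum_{i\in A}\hat x_i\|\ge cN^{1/r}$.*

*Proof.* a) We may assume that $\|\hat x_i\|\le1$ and that $\|x_i\|_n\to b_n$ for each $n$. Then $\sum b_n^r\le1$ by Theorem 3.1 a). The sequence $(x_i)$ is weakly null in $X$. Passing to a subsequence, we choose inductively integers $n_1<n_2<\cdots$ and successive blocks $y_i\in c_{00}(\mathcal T)$ such that

1. $\sum_{n\le n_i}\big(\|x_i-y_i\|_n+|\,\|y_i\|_n-b_n|\big)\le2^{-i}$,
2. $y_i$ is annihilated by $\Phi_{n,n'}$ whenever $n'\le n\le n_i$,
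3. $\|(n_{i+1},\infty)\hat x_i\|\le2^{-i}$.

Condition 2 holds as soon as $y_i$ is supported at high enough levels, since these sets are finite and consist of finitely supported functionals. The second inequality in a) follows from condition 1 and the upper $\ell_p$ estimate in $X$.

Put $G_i=(n_i,n_{i+1}]\hat x_i$. By Theorem 3.1 b), after passing to a further subsequence we have $\|\sum_AG_i\|\le36N^{1/r}$ whenever $\#A=N$ and $\min A$ is large. Let $h=\min A$. For $i\in A$, conditions 1 and 3 give
$$\big\|\hat x_i-[0,n_h]\hat y_i-(n_h,n_i]\hat y_i-G_i\big\|\le2^{1-i}.$$
By Theorem 3.1 c), conditions 1 and 2, and Lemma 4.1,
$$\Big\|[0,n_h]\sum_{i\in A}\hat y_i\Big\|\le\Big(\sum_{n\le n_h}\Big\|\sum_{i\in A}y_i\Big\|_n^r\Big)^{1/r}\le2C_1N^{1/r}.$$
Theorem 3.1 c) also gives
$$\sum_{i\in A}\|(n_h,n_i]\hat y_i\|\le N\Big(\sum_{n>n_h}b_n^r\Big)^{1/r}+1.$$
The right side is at most 2 when $h$ is large. Adding these estimates proves a).

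b) Suppose that $\|x_i\|_0\to0$. Then $(\hat x_i)$ is escaping, so a subsequence is a summable perturbation of a block sequence in $\mathcal X$. Theorem 3.1 a) applies.

Otherwise a subsequence of $(x_i)$ is a summable perturbation of a block sequence in $X$ whose norms are bounded below. Then Lemma 4.2 applies, because $\|\sum_A\hat x_i\|\ge\|\sum_Ax_i\|_k$. ∎

*Proof of Theorem 1.2.* We have seen that $E$ is a quotient of $Z$. Let $V$ be a subspace of $Z$ and let $T:V\to Z$ be an operator. Take $\lambda$ from Theorem 3.1 d), and put $Kv=Tv-\lambda v$.

Suppose that $K$ is not compact. By reflexivity there is a weakly null sequence $(v_i)$ in $V$ with $\inf\|Kv_i\|>0$. Apply Proposition 5.1 a) first to $(v_i)$ and then to $(Kv_i)$. Then apply b) to the resulting subsequence of $(Kv_i)$. We obtain $c>0$ and sets $A_k$ with $\#A_k=2^k$, for which the vectors
$$u_k=2^{-k/r}\sum_{i\in A_k}v_i\in V$$
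are bounded and satisfy $\|Ku_k\|\ge c$.

The $0$-th coordinates of $u_k$ and of $Ku_k$ have norm $O(2^{-k(1/r-1/p)})$. So $(u_k)$ and $(Tu_k)$ are both escaping. Theorem 3.1 d) gives $\|Ku_k\|\to0$, a contradiction. ∎

*Proof of Theorem 1.1.* Apply Theorem 1.2 to $E^*$, and put $Y=Z^*$. The adjoint of the surjection $Z\to E^*$ embeds $E$ into $Y$. The adjoint of an operator $T:Y\to Y/Y_0$ maps the subspace $Y_0^\perp$ of $Z$ into $Z$. It is therefore a multiple of the inclusion plus a compact operator. Taking adjoints again gives the assertion about $T$. ∎

**Remark 5.2.** Superreflexivity was used only to obtain (4.1). Theorem 1.2 therefore holds for every quotient of a space with such a decomposition, and Theorem 1.1 holds for every subspace of one.

Two natural questions are not settled here. We do not show that $Y$ and $Z$ can be taken superreflexive. Nor do we treat all separable reflexive $E$. The upper estimate in Proposition 5.1 a) passes to quotients of $Z$, so a space with an $\ell_1$ spreading model, such as the Figiel–Johnson form of Tsirelson's space, is not a quotient of any space constructed in this way.
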